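\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corol}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lag}{\mathrm{Lag}}
\newcommand{\fr}{\mathfrak}
\begin{document}
\title{Generalized complex structures on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\def\thefootnote{*}\footnotetext[1]{{\it 2020 Mathematics Subject
Classification: 53D18, 53D17, 57R15, 14M27}.}}
\begin{center}\begin{minipage}{12cm}
A{\footnotesize BSTRACT. We prove that every generalized almost
complex structure on an open manifold is homotopic to an integrable
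one. There is no restriction on the dimension or on the topology of
the manifold. If the manifold has finite homotopy type, the Courant
bracket may also be twisted by any closed $3$-form. The integrable
structures are induced from a holomorphic Dirac structure on an
explicit homogeneous space. Their type is at most one on a dense open
set, and in general it must jump.}
\end{minipage}\end{center}
\vspace{5mm}

A generalized complex structure on a manifold $M^{2n}$, in the sense
of Hitchin \cite{Ht} and Gualtieri \cite{G1}, is an endomorphism of
$T^{big}M=TM\oplus T^*M$ subject to an algebraic condition and an
integrability condition. Up to homotopy, a solution of the algebraic
condition is a pair $(J_+,J_-)$ of almost complex structures on $M$,
which may be chosen independently of each other \cite{G1}. A
symplectic form gives a pair $(J,-J)$ and a complex structure gives a
pair $(J,J)$. The basic existence problem is to decide which homotopy
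classes contain an integrable structure.

On an open manifold there are classical answers for special classes.
Gromov's theorem on symplectic forms covers the pairs $(J,-J)$
\cite{Gr,EM}. The theorem of Gromov and Landweber on complex
structures covers the pairs $(J,J)$ if $M$ has the homotopy type of a
complex of dimension at most $n$ \cite{La}. For regular Poisson
structures there is the $h$-principle of Fernandes and Frejlich
\cite{FF}.

A general class, however, contains no structure of constant type, and
this is the difficulty. An integrable structure has an underlying
Poisson bivector field \cite{Cr,G1,V}, so the set where its type
equals $k$ is a union of symplectic leaves of codimension $2k$. For a
generic non integrable structure this set has codimension $k(k-1)$.
This discrepancy, together with Bott's vanishing theorem \cite{Bo},
suggests that integrability might restrict the characteristic classes.
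The systematic constructions of \cite{CG,CKW} treat the {\it stable}
structures, whose type jumps along a smooth or normal crossing
divisor. For these, Cavalcanti and Wensink \cite{CW} have recently
found obstructions on closed four-manifolds.

In this paper we solve the existence problem for all open manifolds:
{\it every generalized almost complex structure on an open manifold
is homotopic to an integrable one} (Theorem \ref{main}). The method is
to induce the structure from a fixed model, by the operation which
defines the generalized complex submanifolds of \cite{BB,V}. The paper
is organized as follows.

In Section 1 we recall induced structures, and we encode a homotopy
class by a Lagrangian subbundle of $T^{1,0}M\oplus(T^{1,0}M)^*$. Most
of this section is standard linear algebra.

In Section 2 we construct the model, which is a holomorphic Dirac
structure on a homogeneous space of $SO(4n+1,\C)\times SO(4n,\C)$. It
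has two properties. It carries every stable homotopy class, and it is
a finite union of strata in each of which the leaves have complex
codimension at most one. The tools are the Courant algebroids of
\cite{LM}, the Lagrangian subalgebras of Karolinsky's classification,
and a computation of ranks along group orbits in the manner of
\cite{EL,LY}. What we add is the choice of the space and of the
subalgebra for which both properties hold at once.

In Section 3 we show that the bound ``at most one'' is exactly what
general position requires on a complex of dimension $2n-1$. We then
apply Gromov's theorem, as Haefliger did for foliations \cite{Ha}.
We end with some consequences, and with an example which shows that
the statement is false for closed manifolds. The existence problem on
closed manifolds is not settled here.

\section{Lagrangian subbundles and induced structures}
Manifolds are smooth, connected, second countable and without
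boundary, and {\it open} means non compact. The index $c$ denotes
complexification. As in \cite{V}, the bundle $T^{big}M$ has the metric
$$g((X,\alpha),(Y,\beta))=\tfrac12(\alpha(Y)+\beta(X))$$
and, for a closed $3$-form $H$, the twisted Courant bracket
\begin{equation}\label{bracket}
\begin{split}
[(X,\alpha),(Y,\beta)]_H=\big([X,Y],\ &L_X\beta-L_Y\alpha
+\tfrac12d(\alpha(Y)-\beta(X))\\ &-i(Y)i(X)H\big).
\end{split}
\end{equation}
We extend both complex bilinearly, and we allow $H$ to be complex. An
isotropic subspace or subbundle of half the dimension is called {\it
Lagrangian}. A {\it complex $H$-Dirac structure} is a Lagrangian
subbundle of $T^{big}_cM$ whose sections are closed under
(\ref{bracket}). A complex $2$-form $B$ acts by
$e^B(X,\alpha)=(X,\alpha+i(X)B)$, and $e^B$ sends $H$-Dirac structures
to $(H+dB)$-Dirac structures.

A {\it generalized almost complex structure} is a $g$-skew-symmetric
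endomorphism $\Phi$ of $T^{big}M$ with $\Phi^2=-Id$. We identify it
with its $i$-eigenbundle $L$, which is an arbitrary Lagrangian
subbundle of $T^{big}_cM$ such that $L\cap\bar L=0$. For real $H$, it
is {\it $H$-integrable} if $L$ is an $H$-Dirac structure, and {\it
integrable} if this holds for $H=0$. Its {\it type} at a point is
$\dim_\C(L\cap T_c^*M)$. A real form $b$ sends $L$ to the structure
$e^bL$, which is homotopic to $L$ and has the same type.

For a complex vector space $V$ of dimension $m$, put
$V^{big}=V\oplus V^*$ and let $\Lag(V)\cong O(2m)/U(m)$ be the variety
of Lagrangian subspaces of $V^{big}$. For $\ell\in\Lag(V)$ put
$$t(\ell)=\dim(\ell\cap V^*)=\mathrm{codim}\,(pr_V\ell).$$
The parity $\epsilon$ of $t(\ell)$ distinguishes the two components
$\Lag^\epsilon(V)$. Each is a flag manifold, so it is simply connected
and has a CW decomposition with cells of even dimension only.

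A linear map $F:V\to W$ is {\it transverse} to $\ell\in\Lag(W)$ if
$F(V)+pr_W\ell=W$, that is, if $F^*$ is injective on $\ell\cap W^*$.
In that case
\begin{equation}\label{pull}
F^!\ell=\{(v,F^*\xi)\,/\,(Fv,\xi)\in\ell\}
\end{equation}
belongs to $\Lag(V)$, depends smoothly on $(F,\ell)$, and satisfies
$t(F^!\ell)=t(\ell)$. We use the following standard fact; see
\cite{Bu}, where the proof does not depend on the field of
coefficients.

\begin{prop}\label{induced}
Let $\Lambda$ be a complex $\eta$-Dirac structure on $U$. If the
complexified differential of $f:M\to U$ is everywhere transverse to
$\Lambda$, then $f^!\Lambda$ is a complex $f^*\eta$-Dirac structure on
$M$.
\end{prop}

If $f$ is an embedding and both $\Lambda$ and $f^!\Lambda$ are
generalized complex, $f^!\Lambda$ is the induced structure studied in
\cite{BB,V}. The next lemma is the pointwise part of Gualtieri's
holomorphic reduction \cite{G2}.

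\begin{lemma}\label{normal}
Let $J$ be an almost complex structure on $M$, let $\omega$ be a
positive $(1,1)$-form, and let $\ell$ be a Lagrangian subbundle of
$(T^{1,0}M)^{big}$. Then
\begin{equation}\label{Lell}
L(\ell)=e^{i\omega}(\ell\oplus T^{0,1}M)
\end{equation}
is a generalized almost complex structure. Every generalized almost
complex structure is homotopic to one of this form.
\end{lemma}
\begin{proof}
The bundle $L=L(\ell)$ is Lagrangian, and $L\cap\bar L$ is the kernel
of the Hermitian form $g(u,\bar u)$ on $L$. Write
$u=e^{i\omega}(x+y,\xi)$, where $(x,\xi)\in\ell$ and $y\in T^{0,1}M$.
With the norms defined by $|x|^2=-i\omega(x,\bar x)$, we get
$$g(u,\bar u)=|y|^2+\mathrm{Re}\,\xi(\bar y)-|x|^2.$$
Completing the square in $y$ leaves the form
$-|x|^2-\frac14|\xi|^2$, which is negative definite on $\ell$. Hence
the kernel is zero.

Conversely, given $\Phi$, choose a maximal $g$-positive,
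$\Phi$-invariant subbundle $C_+\subset T^{big}M$. This is a reduction
from $U(n,n)$ to $U(n)\times U(n)$. After applying $e^b$ for a real
form $b$, the bundle $C_+$ is the graph of a Riemannian metric
$\gamma$. There is a $\gamma$-orthogonal almost complex structure $J$
such that $L\cap(C_+)_c=\{(y,\gamma y)\,/\,y\in T^{0,1}M\}$. For
$\omega=\gamma(J\cdot,\cdot)$ this bundle equals
$e^{i\omega}T^{0,1}M$. Thus $e^{-i\omega}L$ is Lagrangian and contains
$T^{0,1}M$, so it has the form $\ell\oplus T^{0,1}M$.
\end{proof}

Accordingly, we need to compare Lagrangian subbundles up to homotopy.
A {\it pair} $(V,\ell)$ over a CW complex $K$ consists of a complex
vector bundle $V$ and a Lagrangian subbundle $\ell\subset V^{big}$.
Its {\it rank} is the rank of $V$. If $K$ is connected, its {\it
parity} is that of $t(\ell)$. Note that $(V,V)$ is a pair.

\begin{defin}
Two pairs are {\it stably equivalent}, written $(V,\ell)\sim(W,m)$,
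if there is a bundle $A$ such that $\ell\oplus W\oplus A$ and
$V\oplus m\oplus A$ are homotopic Lagrangian subbundles of
$(V\oplus W\oplus A)^{big}$.
\end{defin}

The relation is symmetric and transitive, and it preserves the parity.

\begin{lemma}\label{stable}
a) If a bundle map $F:V\to W$ is transverse to $m$, then
$(V,F^!m)\sim(W,m)$.

b) If $V$ has rank $n$, $\dim K\leq2n-2$ and
$(V,\ell_0)\sim(V,\ell_1)$, then $\ell_0$ and $\ell_1$ are homotopic.
\end{lemma}
\begin{proof}
a) The maps $(v,w)\mapsto Fv+sw$ and $(v,w)\mapsto sFv+w$ from
$V\oplus W$ to $W$ are transverse to $m$ for $0\leq s\leq1$. Pulling
back $m$ by these maps joins $F^!m\oplus W$ to $V\oplus m$.

b) By the proof of a) for $F=Id$, the bundle $V\oplus\ell_1$ is
homotopic to $\ell_1\oplus V$. Hence $\ell_0\oplus A$ and
$\ell_1\oplus A$ are homotopic for some bundle $A$. The fibrations
$$O(2m)/U(m)\longrightarrow O(2m+2)/U(m+1)\longrightarrow S^{2m}
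\qquad(m\geq n)$$
show that the inclusion $\Lag(V_x)\to\Lag(V_x\oplus A_x)$ is
$(2n-1)$-connected. Since $K\times[0,1]$ has dimension at most $2n-1$,
the homotopy can be compressed into $\Lag(V)$ with its ends fixed.
\end{proof}

By a), isomorphic pairs and homotopic pairs are stably equivalent, and
$(V\oplus A,\ell\oplus A)\sim(V,\ell)$.

Pairs will also appear as {\it triples} $(E,\ell,C)$. Here $E$ is a
complex bundle with a non degenerate symmetric bilinear form, and
$\ell,C$ are Lagrangian subbundles. A Lagrangian complement $V$ of $C$
identifies $E$ with $V^{big}$ and $C$ with $V^*$, and so it gives a
pair $(V,\ell)$. The space of complements is affine. Hence the stable
class $[E,\ell,C]$ of this pair is well defined, and it is unchanged
by homotopies of $\ell$ and of $C$. If $\ell'\cap C'=0$, then $\ell'$
itself is a complement of $C'$, and therefore
\begin{equation}\label{cancel}
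[E\oplus E',\ell\oplus\ell',C\oplus C']=[E,\ell,C].
\end{equation}

\section{A homogeneous Dirac manifold}
Let $D$ be a connected, complex, semisimple group whose Lie algebra
$\fr d$ has an invariant, non degenerate, symmetric form
$\langle\,,\rangle$. Let $S\subset D$ be an algebraic subgroup whose
Lie algebra is Lagrangian, and put $Z=D/S$. We denote by
$a:\fr d\to\Gamma(T^{1,0}Z)$ the infinitesimal action, with the sign
that makes it a homomorphism. The stabilizer $\fr s_z=\ker a_z$ is
Lagrangian at every point.

By \cite{LM}, the trivial bundle $Z\times\fr d$ is then an exact
Courant algebroid. Its anchor is $a$, its cotangent subbundle is
$a^*(T^*_zZ)=\fr s_z$, and its bracket, in the non skew form, is
\begin{equation}\label{action}
[u,v]=[u,v]_{\fr d}+a(u)v-a(v)u+a^*\langle du,v\rangle.
\end{equation}
The verification is algebraic and applies to holomorphic sections.
Formula (\ref{action}) shows that $Z\times\fr l$ is a holomorphic
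Dirac structure for every Lagrangian subalgebra $\fr l\subset\fr d$.
We need its smooth version.

\begin{prop}\label{smooth}
There is a closed complex $3$-form $\eta_Z$ on $Z$ with the following
property. Each Lagrangian subalgebra $\fr l$ defines a smooth
Lagrangian subbundle $\ell_Z\subset(T^{1,0}Z)^{big}$ such that
$\ell_Z\oplus T^{0,1}Z$ is a complex $\eta_Z$-Dirac structure. The
pair $(T^{1,0}Z,\ell_Z)$ represents the triple
$(\fr d,\fr l,\fr s_z)$. In particular,
$$pr\,\ell_Z=a_z(\fr l),\qquad t(\ell_Z)=\dim(\fr l\cap\fr s_z).$$
\end{prop}
\begin{proof}
Choose holomorphic isotropic splittings of $a$ over the sets $Z_i$ of
an open cover. They identify $Z_i\times\fr d$ with
$(T^{1,0}Z_i)^{big}$, with the bracket twisted by a closed holomorphic
$3$-form $\eta_i$. Let $\ell_i$ be the image of $\fr l$. The bundle
$\ell_i\oplus T^{0,1}Z_i$ is $\eta_i$-Dirac, as one checks on the
holomorphic sections of $\ell_i$ and the antiholomorphic coordinate
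vector fields.

Two splittings differ by a holomorphic $2$-form $B_{ij}$, so that
$\ell_j=e^{B_{ij}}\ell_i$ and $\eta_j=\eta_i+dB_{ij}$. A partition of
unity gives smooth $(2,0)$-forms $B_i$ with $B_{ij}=B_i-B_j$. Then
$\ell_Z=e^{B_i}\ell_i$ and $\eta_Z=\eta_i+dB_i$ are globally defined.
They are what one gets from a smooth isotropic splitting of $a$, and
they have the stated properties.
\end{proof}

The next proposition chooses $\fr l$ so that the leaves are as large
as we shall need.

\begin{prop}\label{excess}
Assume that a Borel subgroup $\mathcal B\subset D$ has finitely many
orbits in $Z$. Then each of the two components of the variety of
Lagrangian subspaces of $\fr d$ contains a subalgebra $\fr l$ of
$\fr b=\mathrm{Lie}\,\mathcal B$ with the following property. Along
every $\mathcal B$-orbit $O$, the function $\dim(\fr l\cap\fr s_z)$ is
constant and equals $c$ or $c+1$, where $c=\mathrm{codim}_\C O$.
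\end{prop}
\begin{proof}
We have $\fr b^\perp=[\fr b,\fr b]=:\fr n$. The quotient
$\fr t=\fr b/\fr n$ inherits a non degenerate form, and its dimension
is even because $\dim\fr d$ is even. The inverse image
$\fr l\subset\fr b$ of a Lagrangian subspace $\tau\subset\fr t$ is
Lagrangian in $\fr d$. It is a subalgebra, since it contains
$[\fr b,\fr b]$. Two Lagrangian subspaces lie in the same component
iff their intersection has even codimension in them. Hence the two
components for $\tau$ lead to the two components for $\fr l$.

The image $\tau_z$ of $\fr b\cap\fr s_z$ in $\fr t$ is the coisotropic
reduction of $\fr s_z$, so it is Lagrangian. It depends only on the
orbit $O$ of $z$, because $\mathcal B$ acts trivially on $\fr t$. We
write it as $\tau_O$. Next,
$$c=\dim\fr d/(\fr b+\fr s_z)=\dim(\fr b+\fr s_z)^\perp
=\dim(\fr n\cap\fr s_z).$$
The projection $\fr l\cap\fr s_z\to\fr t$ has kernel
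$\fr n\cap\fr s_z$ and image $\tau\cap\tau_O$. Therefore
\begin{equation}\label{rank}
\dim(\fr l\cap\fr s_z)=c+\dim(\tau\cap\tau_O).
\end{equation}
Each component of the variety of the subspaces $\tau$ is irreducible,
and the condition $\dim(\tau\cap\tau_O)\leq1$ defines a non empty
Zariski open subset of it. There are finitely many orbits, so some
$\tau$ satisfies all these conditions.
\end{proof}

We now describe the two homogeneous spaces that we shall use.

\begin{example}\label{exZ}
Let $Q=\C^{2N}$, $N\geq2$, with the standard bilinear form, and let
$Q'=Q\oplus\C e$, where $e$ is a unit vector orthogonal to $Q$. Put
$D_0=SO(Q')\times SO(Q)$. We identify $\fr{so}(Q')$ with
$\wedge^2Q'=\wedge^2Q\oplus(Q\wedge e)$, and $Q\wedge e$ with $Q$. We
give the first factor the form induced on $\wedge^2Q'$, and the second
factor the opposite of the form induced on $\wedge^2Q$. Then we have
an orthogonal sum
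\begin{equation}\label{d0}
\fr d_0=\fr e\oplus Q,\qquad \fr e=\wedge^2Q\oplus\wedge^2Q,
\end{equation}
and the antidiagonal $\fr a=\{(x,-x)\}$ is Lagrangian in $\fr e$.

Let $\mathcal X$ be one component of the variety of Lagrangian
subspaces of $Q$. For $k\in\mathcal X$ we have $Q=k\oplus\bar k$. Let
$P_1\subset SO(Q')$ be the stabilizer of $k$, and let
$P_2\subset SO(Q)$ be the stabilizer of $\bar k$. These parabolic
subgroups share the Levi subgroup $GL(k)$, whose Lie algebra is
$k\wedge\bar k$. Let $S(k)\subset P_1\times P_2$ consist of the
elements whose two Levi components are equal. With respect to
(\ref{d0}), its Lie algebra is $\fr s'(k)\oplus k$, where
\begin{equation}\label{sprime}
\fr s'(k)=\{(x+y,\,x+y')\,/\,x\in k\wedge\bar k,\
y\in\wedge^2k,\ y'\in\wedge^2\bar k\}.
\end{equation}
This algebra is isotropic and has dimension
$2N^2=\frac12\dim\fr d_0$, so it is Lagrangian. From (\ref{sprime}) we
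also read that
\begin{equation}\label{anti}
\fr s'(k)\cap\fr a=0.
\end{equation}

Fix $k_0\in\mathcal X$ and put $Z_0=D_0/S(k_0)$. The group
$SO(2N,\R)$ is transitive on $\mathcal X$, and the stabilizer of $k_0$
lies in $GL(k_0)$. Hence
$$j(gk_0)=(g,g)S(k_0),\qquad g\in SO(2N,\R),$$
defines an embedding $j:\mathcal X\to Z_0$ such that
$\fr s_{j(k)}=\fr s'(k)\oplus k$.

A Borel subgroup $\mathcal B$ of $D_0$ has finitely many orbits in
$Z_0$. Indeed, with $P=P_1\times P_2$, it has finitely many orbits in
$D_0/P$ by the Bruhat decomposition. The fiber of $Z_0\to D_0/P$ is
$GL(N,\C)$, on which $P$ acts through its Levi quotient
$GL(N,\C)\times GL(N,\C)$ by left and right translations. The
intersection of $P$ with any Borel subgroup of $D_0$ projects onto a
Borel subgroup of this quotient \cite[\S14]{Br}. Such a subgroup has
finitely many orbits in the fiber, again by the Bruhat decomposition.
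\end{example}

\begin{example}\label{exY}
Let $G=SL(2,\C)$, viewed as the quotient of $G\times G$ by the
diagonal. Give $\fr g\oplus\fr g$ the form
$\lambda\,\mathrm{tr}\oplus(-\lambda\,\mathrm{tr})$, where
$\lambda\in\C^*$. The Borel orbits are the two Bruhat cells. The class
of the form $\eta_G$ of Proposition \ref{smooth} is that of the Cartan
$3$-form \cite[\S3]{ABM}. It is $\lambda$ times a fixed non zero
element of $H^3(G,\C)$.

The map $z\mapsto\fr s_z$ goes from $G\simeq S^3$ to a component
$\C P^3$ of the variety of Lagrangian subspaces of $\fr g\oplus\fr g$.
Since $\pi_3(\C P^3)=0$, it is homotopic to the constant map whose
value is the diagonal. The diagonal is transverse to the antidiagonal.
\end{example}

The second example serves only to produce the twist. A reader
interested in the untwisted bracket may take $r=0$ in what follows.
Fix $n\geq1$, a parity $\epsilon$, and non zero real numbers
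$a_1,\dots,a_r$. Put $\mathcal Y=SL(2,\C)^r$, and let
$u_i\in H^3(\mathcal Y,\R)$ be the pullback of the integral generator
of $H^3$ of the $i$-th factor.

\begin{theorem}\label{model}
There exist a connected complex manifold $U=U_0\times\mathcal Y$, a
smooth Lagrangian subbundle $\ell_U\subset(T^{1,0}U)^{big}$, a complex
$2$-form $\beta$ and a real closed $3$-form $\eta$ with the following
properties.

i) The bundle $\Lambda=e^\beta(\ell_U\oplus T^{0,1}U)$ is a complex
$\eta$-Dirac structure, and $[\eta]=\sum a_iu_i$.

ii) $U$ is a finite disjoint union of locally closed complex
submanifolds $O$. Along each of them $pr\,\ell_U\subset T^{1,0}O$, and
$t(\ell_U)$ is constant and equals $c$ or $c+1$, where
$c=\mathrm{codim}_\C O$.

iii) Let $K$ be a connected CW complex of dimension at most $2n-1$,
let $(T,\ell)$ be a pair over $K$ of rank $n$ and parity $\epsilon$,
and let $h:K\to\mathcal Y$ be a map. Then there is a map
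$f_0:K\to U_0$ such that $(f_0,h)^*(T^{1,0}U,\ell_U)\sim(T,\ell)$.
\end{theorem}
\begin{proof}
Take $N=2n$ in Example \ref{exZ} and fix a Lagrangian subspace
$\ell_0\subset Q$. Let $\mathcal X$ be the component formed by the
subspaces $k$ for which $\dim(k\cap\ell_0)$ has parity $\epsilon$.
Let $Z=Z_0\times\mathcal Y$ be the product of the space of Example
\ref{exZ} and $r$ copies of Example \ref{exY}, with parameters
$\lambda_1,\dots,\lambda_r$. Thus
$$\fr d=\fr e\oplus Q\oplus(\fr g\oplus\fr g)^r,$$
and a Borel subgroup has finitely many orbits in $Z$. Let
$\fr a_{\mathcal Y}$ be the sum of the antidiagonals of the last $r$
summands. Use Proposition \ref{excess} to choose $\fr l$ in the same
component as the Lagrangian subspace
$\fr a\oplus\ell_0\oplus\fr a_{\mathcal Y}$. Let $U_0$ be a tubular
neighborhood of $j(\mathcal X)$ in $Z_0$, and let $\ell_U$ be the
restriction to $U$ of the bundle of Proposition \ref{smooth}. Then ii)
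holds for the intersections of $U$ with the Borel orbits.

The space $\mathcal X$ has no odd cohomology, so $u_1,\dots,u_r$ is a
basis of $H^3(U,\C)$. The Courant algebroid of $Z$ is the product of
those of its factors. By Example \ref{exY}, we can therefore choose
the $\lambda_i$ so that $[\eta_Z|_U]=\sum a_iu_i$. Write a real
representative of this class as $\eta=\eta_Z+d\beta$. This gives i).

To prove iii), note that $\ell$ is a bundle of rank $n$ over a complex
of dimension at most $2n-1$. Hence there is a bundle $A$ of rank $n$
such that $\ell\oplus A$ is trivial. A Lagrangian complement of
$\ell\oplus A$ in $(T\oplus A)^{big}$ is dual to $\ell\oplus A$. So
there is an isometry $(T\oplus A)^{big}\cong K\times Q$ which sends
$\ell\oplus A$ to $K\times\ell_0$. It sends $T^*\oplus A^*$ to a
Lagrangian subbundle $\kappa$ of $K\times Q$. Since
$\dim(\kappa\cap\ell_0)=t(\ell)$, this subbundle is a map
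$\kappa:K\to\mathcal X$. The stable class of $(T,\ell)$ is then
$[Q,\ell_0,\kappa]$.

Put $f_0=j\circ\kappa$. The pair $(f_0,h)^*(T^{1,0}U,\ell_U)$
represents the triple
$$\big(\fr d,\ \fr l,\ \fr s'(\kappa)\oplus\kappa\oplus\fr s_h\big),$$
where $\fr s_h$ is the family of the stabilizers of the points
$h(x)\in\mathcal Y$. Deform $\fr l$ to
$\fr a\oplus\ell_0\oplus\fr a_{\mathcal Y}$. By Example \ref{exY},
deform $\fr s_h$ to the sum of the diagonals, which is transverse to
$\fr a_{\mathcal Y}$. Now (\ref{anti}) and (\ref{cancel}) remove all
the summands except $Q$, and we are left with $[Q,\ell_0,\kappa]$.
\end{proof}

\section{Existence of integrable structures}
We keep the notation of Theorem \ref{model}. For a complex vector
space $V$ of dimension $n$, let $\mathcal H(V)$ be the manifold of the
couples $(z,F)$, where $z\in U$ and $F:V\to T^{1,0}_zU$ is complex
linear. Let $\mathcal R(V)\subset\mathcal H(V)$ be the open subset
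where $F$ is transverse to $\ell_U$. Formula (\ref{pull}) defines a
map
$$\Psi:\mathcal R(V)\longrightarrow\Lag(V),\qquad
\Psi(z,F)=F^!\ell_U.$$
These constructions are $GL(V)$-equivariant, so they apply fiberwise
to a vector bundle of rank $n$.

\begin{lemma}\label{general}
The inclusion $\mathcal R(V)\to\mathcal H(V)$ is $(2n-1)$-connected.
\end{lemma}
\begin{proof}
Let $O$ be a stratum, with codimension $c$ and $t=t(\ell_U|_O)$. Over
$O$, the quotient $T^{1,0}U/pr\,\ell_U$ is a vector bundle of rank
$t$. The couples $(z,F)$ with $z\in O$, for which the map from $V$ to
this quotient has rank $p<t$, form a submanifold of $\mathcal H(V)$.
Its complex codimension is $c+(n-p)(t-p)$. If $t\leq n$, this is at
least $c+n-t+1\geq n$, because $t\leq c+1$. If $t>n$, then already
$c\geq n$. So the complement of $\mathcal R(V)$ is a closed set which
is a finite union of submanifolds of real codimension at least $2n$.
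The lemma follows by transversality.
\end{proof}

\begin{prop}\label{formal}
Let $K$, $(T,\ell)$ and $h$ be as in Theorem {\rm\ref{model} iii)}.
Then the bundle $\mathcal R(T)\to K$ has a section $(f,F)$ such that
$F^!\ell_U$ is homotopic to $\ell$ and the $\mathcal Y$-component of
$f$ is homotopic to $h$.
\end{prop}
\begin{proof}
By Lemma \ref{general}, the section $((f_0,h),0)$ of $\mathcal H(T)$
is homotopic to a section $(f,F)$ of $\mathcal R(T)$. Lemma
\ref{stable} a) and Theorem \ref{model} iii) give
$$(T,F^!\ell_U)\sim f^*(T^{1,0}U,\ell_U)\sim(T,\ell).$$
By Lemma \ref{stable} b), the bundles $F^!\ell_U$ and $\ell$ are
homotopic over the $(2n-2)$-skeleton of $K$. This proves the
proposition when $\dim K\leq2n-2$.

Apply this case to the $(2n-2)$-skeleton $K'$ of
$\Lag^\epsilon(\C^n)$, with $T$ trivial, $\ell$ tautological and $h$
constant. We get a map $s:K'\to\mathcal R(\C^n)$ such that
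$\Psi\circ s$ is homotopic to the inclusion of $K'$, and such that the
$\mathcal Y$-component of $s$ is null-homotopic. There are no cells of
dimension $2n-1$ in $\Lag^\epsilon(\C^n)$. Hence every map from
$S^{2n-1}$ to this space can be deformed into $K'$. It follows that
$\Psi_*$ maps the kernel of
$\pi_{2n-1}(\mathcal R(\C^n))\to\pi_{2n-1}(\mathcal Y)$ onto
$\pi_{2n-1}(\Lag^\epsilon(\C^n))$. This holds for every base point,
since $\mathcal R(\C^n)$ is connected and $\Lag^\epsilon(\C^n)$ is
simply connected.

Return to a general $K$. After a homotopy of $\ell$, we may assume
that $\ell=F^!\ell_U$ on the $(2n-2)$-skeleton. Trivialize $T$ over
each cell of dimension $2n-1$. On this cell, $\ell$ and $F^!\ell_U$
differ by an element of $\pi_{2n-1}(\Lag^\epsilon(\C^n))$. Lift this
element to the kernel above, and change $(f,F)$ in the interior of the
cell by the lift. This removes all the differences and does not change
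the homotopy class of the $\mathcal Y$-component of $f$.
\end{proof}

The remaining tool is Gromov's theorem for open manifolds
\cite{Gr}, \cite[Chapter 7]{EM}, which reads as follows. Let
$E\to M$ be a natural fiber bundle over an open manifold, and let
$\mathcal O\subset J^1E$ be an open subset invariant under the
diffeomorphisms of $M$. Then every continuous section of $\mathcal O$
is homotopic, through sections of $\mathcal O$, to the $1$-jet of a
smooth section of $E$.

\begin{theorem}\label{main}
Let $M$ be an open manifold of dimension $2n$. Every generalized
almost complex structure on $M$ is homotopic to an integrable one. If
$M$ has the homotopy type of a finite complex, and $H$ is any real
closed $3$-form, the structure is also homotopic to an $H$-integrable
one.

In both cases the new structure may be chosen with the following
property. The manifold $M$ is a finite disjoint union of submanifolds
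of even codimension, and on each submanifold of codimension $2c$ the
type is constant and equals $c$ or $c+1$. In particular, the type is
at most one on a dense open set.
\end{theorem}
\begin{proof}
By Lemma \ref{normal}, we may assume that the given structure is
$L(\ell)$, for some $J,\omega,\ell$. Let $\epsilon$ be the parity of
$\ell$.

In the first case put $H=0$ and $r=0$. In the second case, a theorem
of Serre \cite{Se} says that every integral class of degree $3$ on a
finite complex has a non zero multiple which is pulled back from
$S^3\simeq SL(2,\C)$. In both cases we can therefore choose
$r,a_1,\dots,a_r$ and a map $h:M\to\mathcal Y$ such that
$[H]=h^*(\sum a_iu_i)$. Let $U,\ell_U,\beta,\eta,\Lambda$ be given by
Theorem \ref{model} for these data.

The open manifold $M$ is homotopy equivalent to a CW complex of
dimension at most $2n-1$. So Proposition \ref{formal} gives a
continuous map $f:M\to U$ with $f^*[\eta]=[H]$, together with a bundle
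map $F:T^{1,0}M\to f^*T^{1,0}U$. The map $F$ is transverse to
$\ell_U$, and $F^!\ell_U$ is homotopic to $\ell$.

The sections of the natural bundle $E=U\times T^*_cM\to M$ are the
couples $(\varphi,\alpha)$ formed by a map $\varphi:M\to U$ and a
complex $1$-form $\alpha$. Let $\mathcal O\subset J^1E$ consist of the
$1$-jets for which the complexified differential of $\varphi$ is
transverse to $\Lambda$, and for which
\begin{equation}\label{final}
L=e^{d\alpha}\varphi^!\Lambda\qquad\text{satisfies}\qquad
L\cap\bar L=0.
\end{equation}
The set $\mathcal O$ is open and invariant under diffeomorphisms. By
(\ref{final}), each of its sections defines a generalized almost
complex structure, and a homotopy of sections defines a homotopy of
structures.

We construct a section of $\mathcal O$. The map $F$ is the
$(1,0)$-part of a real bundle map $TM\to f^*TU$ with complexification
$\hat F=F\oplus\bar F$. The map $\hat F$ is transverse to $\Lambda$.
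Every complex $2$-form is the exterior differential of a field of
$1$-jets of $1$-forms. Choose such a field for the form
$B=i\omega-\hat F^*\beta$. Then
$$e^B\hat F^!\Lambda=e^{i\omega}(F^!\ell_U\oplus T^{0,1}M)
=L(F^!\ell_U).$$
By Lemma \ref{normal}, we have obtained a section of $\mathcal O$. The
structure that it defines is homotopic to $L(\ell)$.

By Gromov's theorem, this section is homotopic in $\mathcal O$ to the
$1$-jet of a smooth couple $(\varphi,\alpha)$. The corresponding
structure $L$ of (\ref{final}) is homotopic to $L(\ell)$, and it is
$\varphi^*\eta$-integrable by Proposition \ref{induced}. Since
$\varphi$ is homotopic to $f$, we have $H=\varphi^*\eta+db$ for a real
$2$-form $b$. Then $e^bL$ is $H$-integrable and is homotopic to the
given structure.

Finally, let $x\in M$ and let $\nu$ be the annihilator of
$pr\,\ell_U$ in $(T^{1,0}_{\varphi(x)}U)^*$. The map $\varphi^*$ sends
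$\nu$ isomorphically onto $L\cap T^*_cM$ at $x$. So the type at $x$ is
the value of $t(\ell_U)$ at $\varphi(x)$. Since $L\cap\bar L=0$, the
map $\varphi^*$ is even injective on $\nu\oplus\bar\nu$. By Theorem
\ref{model} ii), this space contains the conormal space of the stratum
through $\varphi(x)$. Hence $\varphi$ is transverse to every stratum
$O$, and the sets $\varphi^{-1}(O)$ give the required decomposition.
\end{proof}

We now draw some consequences. Recall that the almost complex
structures $J_\pm$ of $\Phi$ are its restrictions to a maximal
positive invariant subbundle and to the orthogonal complement, both
identified with $TM$. Their Chern classes $c_i^\pm$ are the
characteristic classes of $\Phi$ \cite{G1}.

\begin{corol}
Any two almost complex structures on an open manifold are, up to
homotopy, the structures $J_+,J_-$ of an integrable generalized
complex structure.
\end{corol}
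\begin{proof}
Deform both structures so that they are orthogonal for the same metric
$\gamma$. Let them act on the graphs of $\gamma$ and $-\gamma$,
respectively, and apply Theorem \ref{main}.
\end{proof}

\begin{corol}
A generalized almost complex structure on a closed manifold $M^{2n}$
is homotopic to one which is integrable outside a given, arbitrarily
small ball. Moreover, there is no analogue of Bott's vanishing theorem
below the top degree: if a polynomial in the classes $c_i^\pm$, of
degree less than $2n$, vanishes on all generalized complex
$2n$-manifolds, then it vanishes on all generalized almost complex
$2n$-manifolds.
\end{corol}
\begin{proof}
Apply Theorem \ref{main} to the complement of the center $x$ of the
ball, and cut off the homotopy inside the ball. For the second
assertion, use the same theorem and the fact that
$H^k(M)\to H^k(M\setminus\{x\})$ is injective for $k<2n$.
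\end{proof}

The change of type in Theorem \ref{main} cannot be avoided. A
generalized almost complex structure of constant type is homotopic to
the direct sum of a complex structure on a subbundle $E_1\subset TM$
and a symplectic structure on a complement $E_2$ \cite{G1}. For such a
structure, with a compatible complex structure on $E_2$,
\begin{equation}\label{regular}
(TM,J_+)\cong E_1\oplus E_2,\qquad (TM,J_-)\cong E_1\oplus\bar E_2.
\end{equation}
The same formulas hold, with $E_2=0$, for the structure defined by a
holomorphic Poisson bivector field, since this field can be scaled to
zero.

\begin{example}
Let $M=S^6\times\R^2$. Let $J_+$ come from an open embedding of $M$ in
$\C^4$, and let $J_-$ be the product of the octonionic structure of
$S^6$ and the structure of $\C$. Then $c_3^++c_3^-$ takes the value
$\pm2$ on $S^6$. On the other hand, (\ref{regular}) would give
$c_3^++c_3^-=2c_3(E_1)$. This is divisible by $4$, because $c_3$ is
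even for every complex bundle over $S^6$. So the class of $(J_+,J_-)$
contains integrable structures, but all of them change type, and none
is a $B$-field transform of a holomorphic Poisson structure. Locally,
by Bailey's theorem \cite{Ba}, each of them is equivalent to the
product of a symplectic and a holomorphic Poisson structure.
\end{example}

\begin{rem}
Theorem \ref{main} is false for closed manifolds. On the torus $T^4$,
take integral classes $p,q$ of degree $2$ with $p^2=q^2=0$ and
$pq=1$. Let $E_1,E_2$ be the line bundles with Chern classes $p+q$ and
$p-q$. The bundle $E_1\oplus E_2$ has vanishing $w_2$, Euler class and
Pontryagin class, so it is isomorphic to the tangent bundle by the
Dold--Whitney theorem \cite{DW}. The splitting defines a generalized
almost complex structure of type one, for which
$c_1^++c_1^-=2(p+q)$. An integrable structure in the same class would
have odd type, hence type one everywhere. It would define a
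transversely holomorphic foliation \cite{CN}, whose normal bundle
would have Chern class $p+q$ by (\ref{regular}). Bott's theorem
\cite{Bo} forces the square of this class to vanish, whereas
$(p+q)^2=2$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ABM} A. Alekseev, H. Bursztyn and E. Meinrenken, Pure spinors
on Lie groups, Ast\'erisque 327 (2009), 131--199.
\bibitem{Ba} M. Bailey, Local classification of generalized complex
structures, J. Differential Geom. 95 (2013), 1--37.
\bibitem{BB} O. Ben-Bassat and M. Boyarchenko, Submanifolds of
generalized complex manifolds, J. Symplectic Geom. 2 (2004), 309--355.
\bibitem{Br} A. Borel, Linear Algebraic Groups, 2nd ed., Springer, New
York, 1991.
\bibitem{Bo} R. Bott, On a topological obstruction to integrability,
Proc. Sympos. Pure Math. 16, Amer. Math. Soc., 1970, 127--131.
\bibitem{Bu} H. Bursztyn, A brief introduction to Dirac manifolds, in:
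Geometric and Topological Methods for Quantum Field Theory, Cambridge
Univ. Press, 2013, 4--38.
\bibitem{CG} G. R. Cavalcanti and M. Gualtieri, Stable generalized
complex structures, Proc. London Math. Soc. 116 (2018), 1075--1111.
\bibitem{CKW} G. R. Cavalcanti, R. L. Klaasse and A. Witte,
Self-crossing stable generalized complex structures, arXiv:2004.07559.
\bibitem{CW} G. R. Cavalcanti and B. Wensink, Symplectizing stable
generalized complex four-manifolds, arXiv:2611.29572.
\bibitem{CN} H. Chen and X. Nie, Odd type generalized complex
structures on $4$-manifolds, arXiv:1210.0953.
\bibitem{Cr} M. Crainic, Generalized complex structures and Lie
brackets, Bull. Braz. Math. Soc. 42 (2011), 559--578.
\bibitem{DW} A. Dold and H. Whitney, Classification of oriented sphere
bundles over a $4$-complex, Ann. of Math. 69 (1959), 667--677.
\bibitem{EM} Y. Eliashberg and N. Mishachev, Introduction to the
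$h$-Principle, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.
\bibitem{EL} S. Evens and J.-H. Lu, On the variety of Lagrangian
subalgebras II, Ann. Sci. \'Ecole Norm. Sup. 39 (2006), 347--379.
\bibitem{FF} R. L. Fernandes and P. Frejlich, An $h$-principle for
symplectic foliations, Int. Math. Res. Not. (2012), 1505--1518.
\bibitem{Gr} M. Gromov, Stable mappings of foliations into manifolds,
Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969), 707--734.
\bibitem{G1} M. Gualtieri, Generalized complex geometry, Ann. of Math.
174 (2011), 75--123.
\bibitem{G2} M. Gualtieri, Generalized K\"ahler geometry, Comm. Math.
Phys. 331 (2014), 297--331.
\bibitem{Ha} A. Haefliger, Feuilletages sur les vari\'et\'es ouvertes,
Topology 9 (1970), 183--194.
\bibitem{Ht} N. J. Hitchin, Generalized Calabi-Yau manifolds, Quart.
J. Math. 54 (2003), 281--308.
\bibitem{La} P. S. Landweber, Complex structures on open manifolds,
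Topology 13 (1974), 69--75.
\bibitem{LM} D. Li-Bland and E. Meinrenken, Courant algebroids and
Poisson geometry, Int. Math. Res. Not. (2009), 2106--2145.
\bibitem{LY} J.-H. Lu and M. Yakimov, Group orbits and regular
partitions of Poisson manifolds, Comm. Math. Phys. 283 (2008),
729--748.
\bibitem{Se} J.-P. Serre, Groupes d'homotopie et classes de groupes
ab\'eliens, Ann. of Math. 58 (1953), 258--294.
\bibitem{V} I. Vaisman, Reduction and submanifolds of generalized
complex manifolds, Differential Geom. Appl. 25 (2007), 147--166.
\end{thebibliography}
\end{document}
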